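\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\inv{^{-1}}
\def\HH{\mathcal H}
\def\FF{\mathcal F}
\def\NN{\mathcal N}
\def\eps{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Kazhdan projections in Hecke algebras of buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{46L05, 22D55, 20C08, 20E42, 20G44}

\begin{abstract}
We consider the Hecke pairs that arise from Weyl-transitive actions on thick, locally finite buildings. We show that the universal Hecke $C^*$-algebra has a Kazhdan projection, and the completed group has property (T), if and only if the Coxeter diagram has finite labels and an explicit cosine matrix is positive definite. The condition was known to be sufficient, and Caprace, Lou\'e and Thom proved it necessary in Lorentzian signature. As an application we decide property (T) and the Haagerup property for every split Kac--Moody group over a finite field.
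\end{abstract}

\maketitle

\section*{Introduction}
When a subgroup $\Gamma_0$ of a group $\Gamma$ is commensurable with all its conjugates, one says that $(\Gamma,\Gamma_0)$ is a \emph{Hecke pair}. Its double cosets span a $*$-algebra $\HH(\Gamma,\Gamma_0)$, which takes the place of the group algebra of the quotient. Since the work of Bost and Connes \cite{bc} and of Hall \cite{hal}, the basic questions have been whether this algebra has a universal completion $C^*_u(\Gamma,\Gamma_0)$, whether the representations of that completion come from the group, and what they then say about the group; see also \cite{klq,lp}. Laca and Larsen \cite{ll} treated a class of semidirect products by giving a presentation of the Hecke algebra as a semigroup crossed product.

Here we take up the last question for another class of pairs whose Hecke algebras have a presentation, namely those in which $\Gamma$ acts Weyl-transitively on a thick, locally finite building and $\Gamma_0$ is the stabilizer of a chamber. The Hecke algebra is then determined by a Coxeter system $(W,S)$ and the numbers $q_s+1$ of chambers in the panels. It is generated by projections, so $C^*_u(\Gamma,\Gamma_0)$ exists. Caprace, Lou\'e and Thom \cite{clt}, extending a theorem of Barbasch and Moy \cite{bm}, have recently shown that it is a corner in the $C^*$-algebra of the completion of $\Gamma$. We ask when its trivial character is isolated, which amounts to asking when that completion has Kazhdan's property (T).

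Dymara and Januszkiewicz \cite{dj} proved property (T) when all labels of the diagram are finite and the $q_s$ are very large. Through the work of Kassabov \cite{kas}, Oppenheim \cite{opp} and others, the second hypothesis was weakened to the positive definiteness of the \emph{cosine matrix} $A$ of Definition~\ref{def:hecke}. Apart from an example of Bischof (see \cite{clt}), the first results in the opposite direction for finite labels are those of \cite{clt}. They come from Hecke modules of Lorentzian signature. In particular they give the converse when $A$ is nonsingular and $S$ has a spherical or affine subset of size $|S|-1$, and they give the Haagerup property in the Lorentzian compact hyperbolic cases and some others. In general, however, $A$ has many negative eigenvalues, and the corresponding representations in $O(k,\infty)$ are not by themselves an obstruction to property (T).

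Our main result, Theorem~\ref{main}, is that the converse holds for every diagram and every thickness. Thus a split Kac--Moody group over $\mathbb F_q$ with generalized Cartan matrix $(C_{st})$ has property (T) if and only if
\[
C_{st}C_{ts}\le 3 \ \text{ for } s\neq t \qquad\text{and}\qquad \|M\|<\sqrt q+\frac1{\sqrt q},
\]
where $M$ has zero diagonal and $M_{st}=\sqrt{C_{st}C_{ts}}$ for $s\ne t$. We also show that it has the Haagerup property if and only if the only subdiagrams satisfying this condition are those of finite type. The main theorem applies as well to cocompact actions that are not transitive, provided the projective planes in the building have prime power order, as all known finite planes do.

Our proof starts from the positivity theorem of \cite{clt}, which we prove in the form we need. The new step is to change the building. Subdividing edges of a diagram embeds its Kac--Moody group in a larger one, by a theorem of Marquis \cite{mar}. We show that, as suitably chosen edges become infinitely long, all but one of the negative directions of $A$ disappear from the restriction to the original group. An argument with the Bruhat order then shows that the function of negative type obtained in the limit is unbounded.

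\section{Kazhdan projections in Hecke algebras of buildings}

Throughout, $(W,S)$ is a Coxeter system with $S$ finite, and $m_{st}$ is the order of $st$. Its diagram $D$ has an edge labelled $m_{st}$ whenever $m_{st}\ge3$, and an edge labelled $3$ is called \emph{simple}. A subset $J\subset S$ is \emph{spherical} if $W_J=\langle J\rangle$ is finite. The words \emph{increasing} and \emph{cofinal} refer to the Bruhat order, which is directed. We use \cite{ab,bb,dav,hum} for standard facts.

\begin{definition}\label{def:hecke}
Fix real numbers $q_s>1$, with $q_s=q_t$ when $m_{st}$ is odd. The \emph{Hecke algebra} $\HH=\HH(W,q)$ is the unital $*$-algebra with self-adjoint generators $a_s$, subject to the braid relations and $(a_s-1)(a_s+q_s\inv)=0$. The \emph{cosine matrix} $A$ has $A_{ss}=1$ and $A_{st}=-c_{st}$ for $s\ne t$, where $c_{st}=0$ if $m_{st}=2$ and otherwise
\[
c_{st}=\left(\frac{q_s+q_t+2\sqrt{q_sq_t}\,\cos(2\pi/m_{st})}{(q_s+1)(q_t+1)}\right)^{1/2}.
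\]
We call $J\subset S$ \emph{positive} if $m_{st}<\infty$ for all $s,t\in J$ and the submatrix $A_J$ is positive definite.
\end{definition}

\noindent{\bf Notation.} The products $a_w$ along reduced words form a basis of $\HH$, and $\eps(a_w)=1$ defines the \emph{trivial character}. We write $q_w$ for the corresponding product of the $q_s$. The elements $f_s=(1+q_s\inv)\inv(1-a_s)$ are projections. Hence the universal completion $C^*_u(W,q)$ exists, and in it $\|a_w\|\le1$. A \emph{Kazhdan projection} is a projection $p\in C^*_u(W,q)$ with $\eps(p)=1$ and $a_wp=p$ for all $w$. For a real symmetric matrix $B$ we let $\nu(B)$ be the number of eigenvalues $\le0$, counted with multiplicity.

\begin{remark}\label{ranktwo}
Let $m=m_{st}<\infty$. The subalgebra generated by $a_s,a_t$ is semisimple, and its irreducible representations have dimension one or two. Those of dimension two are indexed by the integers $0<k<m/2$. In the $k$th, $f_s$ and $f_t$ have rank one and $\operatorname{tr}(f_sf_t)$ is given by the formula for $c_{st}^2$ with $2\pi k/m$ in place of $2\pi/m$; see \cite[Theorem 8.3.1]{gp}.

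We also have $c_{st}\le\cos(\pi/m)$. This is clear if $q_s=q_t$. For $m\ge4$ it holds because $q_s+q_t$ and $2\sqrt{q_sq_t}$ are both at most $(q_s+1)(q_t+1)/2$. Comparing with the Coxeter form, we see that spherical subsets are positive.
\end{remark}

The sufficiency of positivity rests on a known estimate, cf.\ \cite{dj,kas,opp}.

\begin{lemma}\label{gap}
Suppose $S$ is positive, and let $\mu$ be the least eigenvalue of $A$. Then the spectrum of $L=\sum_sf_s$ in $C^*_u(W,q)$ lies in $\{0\}\cup[\mu,\infty)$.
\end{lemma}
\begin{proof}
Let $\xi$ be a vector in a $*$-representation. Decomposing under $a_s,a_t$ and using Remark~\ref{ranktwo}, we get $\operatorname{Re}\ip{f_s\xi}{f_t\xi}\ge-c_{st}\|f_s\xi\|\|f_t\xi\|$. Hence
$\|L\xi\|^2\ge\sum_{s,t}A_{st}\|f_s\xi\|\|f_t\xi\|\ge\mu\ip{L\xi}{\xi}$.
\end{proof}

By a \emph{building for $(W,q)$} we mean the set $\Delta$ of chambers of a building of type $(W,S)$, with Weyl distance $\delta$, in which every $s$-panel has $q_s+1$ chambers. From now on we assume that there is one, and we fix $o\in\Delta$. The building axioms and induction on the length of $w$ show that $a_{\delta(d,o)}a_w$ is the average of $a_{\delta(d,c)}$ over the $q_w$ chambers $c$ with $\delta(o,c)=w$. Therefore
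\begin{equation}\label{product}
a_u^*a_w=\frac1{q_uq_w}\sum_{\delta(o,d)=u}\ \sum_{\delta(o,c)=w}a_{\delta(d,c)}.
\end{equation}

Let $V$ be an $\HH$-module with a Hermitian form such that $[h\eta,\zeta]=[\eta,h^*\zeta]$. We call $V$ \emph{locally positive} if the form is positive semidefinite on $V_J=\sum_{s\in J}f_sV$ for every spherical $J$. For finitely supported functions $\xi,\eta:\Delta\to V$ put
\[
P_d\xi=\sum_ca_{\delta(d,c)}\xi(c),\qquad [\xi,\eta]=\sum_d[P_d\xi,\eta(d)].
\]
The next result is a version of the main theorem of \cite{clt} that needs no automorphisms and allows degenerate forms. The geometric part of the proof is in \cite[\S2]{clt}.

\begin{proposition}\label{gate}
If $V$ is locally positive, then $[\xi,\xi]\ge[P_o\xi,P_o\xi]$ for every $\xi$.
\end{proposition}
\begin{proof}
Write $\FF(Y)$ for the functions supported in $Y$. Let $R$ be a residue of spherical type $J$, let $\emptyset\ne Y\subset R$, and put
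\[
\NN(R,Y)=\{\xi\in\FF(R):P_d\xi=0\text{ for all }d\in Y\}.
\]
We first show that $\FF(R)=\FF(Y)+\NN(R,Y)$ and that the form is positive semidefinite on $\NN(R,Y)$.

The subalgebra $\HH_J$ spanned by the $a_w$, $w\in W_J$, embeds in $M_R(\mathbb C)$, with $q_wa_w$ acting as the incidence matrix of the relation $\delta(d,c)=w$. The trace-preserving conditional expectation onto $\HH_J$ sends the matrix unit $e_{dc}$ to $|R|\inv a_{\delta(d,c)}$. Since it is completely positive, the matrix $\Theta=(a_{\delta(d,c)})_{d,c\in R}$ equals $Z^*Z$ for some $Z\in M_R(\HH_J)$. Let $Q$ be the diagonal projection onto $Y$. This $C^*$-algebra is finite-dimensional, so $(ZQ)^*=(ZQ)^*(ZQ)T$ for some $T$. Then $Q\Theta=Q\Theta QTZ$, so $\xi-QTZ\xi\in\NN(R,Y)$ for all $\xi\in\FF(R)$.

Next let $p_J$ be the central projection of $\HH_J$ that supports $\eps$. Then $1-p_J\in\sum_{s\in J}f_s\HH_J$. For $\xi\in\NN(R,Y)$ and $d\in Y$ we have $0=p_JP_d\xi=p_J\sum_c\xi(c)$, whence $\Theta p_J\xi=0$. Thus $[\xi,\xi]=\sum_c[\eta(c),\eta(c)]$, where $\eta=(1-p_J)Z\xi$ has values in $V_J$, and this sum is nonnegative.

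Now let $X$ be the Davis realization of $\Delta$, which is CAT(0) by \cite[Theorem 18.3.1]{dav}. It is covered by compact chambers $X_c$, and a bounded set meets only finitely many of them. For $z\in X$ the set $R(z)=\{c:z\in X_c\}$ is a spherical residue.

Let $z'\ne z$ and $d\in R(z')$, and let $c$ be the projection of $d$ on $R(z)$. We claim that $X_c$ contains every point $r\in[z,z']$ close enough to $z$. Work in an apartment containing $c$ and $d$. There $r$ lies in some $X_{c'}$ with $c'\in R(z)$. A wall separating $c'$ from $c$ does not separate $c$ from $d$. By convexity of the closed half-spaces, $r$ lies on both sides of this wall, hence on the wall. A product of reflections in such walls takes $c'$ to $c$ and fixes $r$, which proves the claim.

Choose $z_0$ with $R(z_0)=\{o\}$, and write $|z|$ for the distance from $z_0$. For $z\ne z_0$ let $Y(z)$ consist of those $c\in R(z)$ for which $X_c$ has a point $r$ with $|r|<|z|$. Suppose $z'\neq z$ and $|z'|\le|z|$. The interior points $r$ of $[z,z']$ satisfy $|r|<|z|$, so by the claim each $d\in R(z')$ projects to some $c\in Y(z)$. Taking $z'=z_0$ shows that $Y(z)\ne\emptyset$. For $\xi\in\NN(z):=\NN(R(z),Y(z))$, the gate property of projections gives $P_d\xi=a_{\delta(d,c)}P_c\xi=0$. It follows that the spaces $\NN(z)$ are mutually orthogonal and are annihilated by $P_o$.

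If $c\ne o$ and $z$ is a point of $X_c$ nearest to $z_0$, then $\FF(\{c\})\subset\NN(z)+\FF(Y(z))$. By induction on the distance from $z_0$ to $X_c$, every $\xi$ is therefore a finite orthogonal sum $\xi_0+\sum_z\xi_z$ with $\xi_0\in\FF(\{o\})$ and $\xi_z\in\NN(z)$. Since $\xi_0(o)=P_o\xi$ and $[\xi_z,\xi_z]\ge0$, the result follows.
\end{proof}

\begin{definition}
Let $\psi:W\to\mathbb R$ satisfy $\psi(1)=0$ and $\psi(w\inv)=\psi(w)$, and extend it linearly to $\HH$ by $\psi(a_w)=\psi(w)$. We say that $\psi$ is of \emph{negative type} if $\psi(h^*h)\le0$ for all $h\in\ker\eps$. We abbreviate $\psi(\delta(c,d))$ to $\psi(c,d)$.
\end{definition}

In what follows, $(z_c)$ denotes a finitely supported real function on $\Delta$.

\begin{corollary}\label{transfer}
Such a function $\psi$ is of negative type if and only if its kernel on $\Delta$ is conditionally negative, that is, $\sum z_cz_d\psi(c,d)\le0$ whenever $\sum z_c=0$.
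\end{corollary}
\begin{proof}
The `if' part follows from \eqref{product}. Conversely, $V=\HH$ with $[h,k]=-\psi(k^*h)$ is locally positive. Apply Proposition~\ref{gate} to $\xi(c)=z_c1$, noting that $P_o\xi\in\ker\eps$.
\end{proof}

In particular the property does not depend on the building, and $\psi(c,d)^{1/2}$ is then a pseudometric. The following lemma is a form of the classical fact that the logarithm of the hyperbolic cosine of distance in real hyperbolic space is conditionally negative \cite{fah}.

\begin{lemma}\label{log}
Let $F:W\to\mathbb R$ satisfy $F(1)=0$, $F(w\inv)=F(w)$ and $F(s)\ge0$ for $s\in S$. Suppose that for some $\kappa>0$
\[
\sum_{c,d}z_cz_dF(c,d)\le\kappa\Big(\sum_cz_cF(o,c)\Big)^2\qquad\text{whenever }\sum_cz_c=0.
\]
Then $F\ge0$, and $\log(1+\kappa F)$ is of negative type.
\end{lemma}
\begin{proof}
Put $H=1+\kappa F$. Given any $(z_c)$, subtract $\sum z_c$ from $z_o$ and apply the hypothesis. This shows that the kernel $H(o,c)H(o,d)-H(c,d)$ is positive semidefinite. So $H(o,c)^2\ge1$, and
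\[
k(c,d)=1-\frac{H(c,d)}{H(o,c)H(o,d)}
\]
is positive semidefinite with $k(c,c)<1$. Hence $|k(c,d)|<1$. For adjacent $c,d$ we have $H(c,d)\ge1$, so $H(o,c)$ and $H(o,d)$ have the same sign. Thus $H\ge1$. Finally, the kernel $\sum_{n\ge1}k(c,d)^n/n=\log H(o,c)+\log H(o,d)-\log H(c,d)$ is positive semidefinite.
\end{proof}

We shall obtain such functions from the reflection representation of $\HH$ (cf.\ \cite{cik,clt}), with one vector adjoined. Call $A'$ a \emph{thinning} of $A$ if it is obtained by replacing with $0$ some pairs of entries $A_{st}=A_{ts}$ with $m_{st}$ even; we allow $A'=A$. Given $x\in\mathbb R^S$, let $V$ have basis $\{\alpha_s\}_{s\in S}\cup\{\omega\}$, and put
\[
[\alpha_s,\alpha_t]=A'_{st},\qquad[\omega,\alpha_s]=x_s,\qquad[\omega,\omega]=0,\qquad f_s\eta=[\eta,\alpha_s]\alpha_s.
\]
If $m_{st}<\infty$, the plane spanned by $\alpha_s,\alpha_t$ is positive definite, and $a_s,a_t$ fix its orthogonal complement. On the plane they either commute, with $m_{st}$ even, or give the representation $k=1$ of Remark~\ref{ranktwo}. So the braid relations hold. The module $V$ is locally positive because $|A'_{st}|\le\cos(\pi/m_{st})$ for $s\neq t$.

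Identify $y\in\mathbb R^S$ with $\sum y_s\alpha_s$, and define
\[
b(w)=\omega-a_w\omega\in\mathbb R^S,\qquad F(w)=\ip{b(w)}{x}=-[a_w\omega,\omega].
\]
Then $F(w\inv)=F(w)$ and $F(s)=(1+q_s\inv)x_s^2$. When $\sum z_c=0$, Proposition~\ref{gate} applied to $\xi(c)=z_c\omega$ gives
\begin{equation}\label{basic}
\sum_{c,d}z_cz_dF(c,d)\le-\ip{A'y}{y},\qquad\text{where } y=\sum_cz_c\,b(\delta(o,c)).
\end{equation}

Two cases can be settled at once. The first is essentially the Lorentzian case of \cite{clt}, and the second is the usual action on a tree.

\begin{lemma}\label{easy}
\begin{enumerate}
\item[(i)] If $\nu(A')=1$ for some thinning $A'$, then there is an unbounded function of negative type.
\item[(ii)] If $m_{st}=\infty$, then there is an increasing function of negative type that is unbounded on $W_{\{s,t\}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $x$ be a unit eigenvector of $A'$ with eigenvalue $\mu\le0$, and let $\kappa>-\mu$. Then $-\ip{A'y}{y}\le\kappa\ip yx^2$ for all $y$, so Lemma~\ref{log} applies by \eqref{basic}. The element $h=|S|\inv\sum_s(1-f_s)$ satisfies
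\[
h(\omega-tx)=\omega-\big(t+|S|\inv(1-t\mu)\big)x,
\]
so $-[h^n\omega,\omega]\ge n/|S|$. Since $h^n$ is a convex combination of the $a_w$ by \eqref{product}, $F$ is unbounded.

(ii) Let $I=S\setminus\{s\}$ and $J=S\setminus\{t\}$. The residues of types $I$ and $J$ are the vertices of a tree whose edges are the residues of type $I\cap J$ \cite{hp}. The $I$-residues of $c$ and $d$ are at distance at most $2k$ exactly when the type of some gallery from $c$ to $d$ is a product of $2k+1$ possibly empty words, alternately in $I$ and $J$. This class of words is closed under taking subwords. Moreover, the type of any gallery from $c$ to $d$ has a reduced word for $\delta(c,d)$ as a subword, and each such reduced word is the type of a gallery from $c$ to $d$. So the distance is an increasing function of $\delta(c,d)$, and it is unbounded on the powers of $st$. Tree metrics are conditionally negative.
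\end{proof}

From here to the end of Proposition~\ref{laced} we assume that all $q_s$ equal one prime power $q$, and that $D$ is \emph{crystallographic}, meaning that its labels lie in $\{3,4,6,\infty\}$. We choose a generalized Cartan matrix $C$ with Coxeter diagram $D$, and take for $\Delta$ the positive building of its Kac--Moody group over $\mathbb F_q$. Put
\[
v=q^{-1/2},\qquad\tau=v+v\inv,\qquad M_{ss}=0,\qquad M_{st}=2\cos(\pi/m_{st})\quad(s\ne t),
\]
so that $A=1-\tau\inv M$. We take $A'=A$, and then
\begin{equation}\label{action}
a_s\alpha_s=-v^2\alpha_s,\qquad a_s\alpha_t=\alpha_t+vM_{st}\alpha_s\quad(t\neq s),\qquad a_s\omega=\omega-(1+v^2)x_s\alpha_s.
\end{equation}
The coordinates of $b(w)$ are thus polynomials in $v$. We write $b^1(w)$ for the value at $v=1$, where \eqref{action} is the usual action of $W$ by reflections.

\begin{lemma}\label{monotone}
Suppose $x\ge0$, and let $\rho(t)$ be the distance in $D$ from $t$ to the support of $x$. Then
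\begin{enumerate}
\item[(i)] each coordinate of $b$ is an increasing function on $W$;
\item[(ii)] $0\le b(w)_t\le v^{\rho(t)}\,b^1(w)_t$;
\item[(iii)] if $sw<w$, then $b(w)_s\ge x_s+\sum_{t\ne s}c_{st}\,b(w)_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
We claim that if $ws>w$, the coordinates of $a_w\alpha_s$ are polynomials in $v$ with nonnegative coefficients. If $w\in W_{\{s,t\}}$ has length $k<m=m_{st}$, then by \eqref{action} the two coordinates are $v^j\sin((j+1)\pi/m)/\sin(\pi/m)$ for $j=k-1,k$, to be read as $(j+1)v^j$ if $m=\infty$. For general $w\ne1$ we argue as in \cite[\S5.4]{hum}. Choose $t$ with $wt<w$, and write $w=w'w''$ with $w''\in W_{\{s,t\}}$ and $w'$ minimal in $wW_{\{s,t\}}$. The case just treated applies to $a_{w''}\alpha_s$, and induction on length applies to $a_{w'}\alpha_s$ and $a_{w'}\alpha_t$. This proves the claim.

If $w$ covers $u$, then $w=u_1su_2$ and $u=u_1u_2$, with lengths adding in both products. Hence
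\[
b(w)-b(u)=a_{u_1}(1-a_s)a_{u_2}\omega=(1+v^2)\,\ip{a_{u_2\inv}\alpha_s}{x}\,a_{u_1}\alpha_s.
\]
This proves (i), and shows that the polynomial $b(w)_t$ has nonnegative coefficients. It is divisible by $v^{\rho(t)}$, because \eqref{action} preserves the set $\omega+\sum_tv^{\rho(t)}\mathbb R[v]\alpha_t$, where $v^\infty=0$. This gives (ii). Finally, if $sw<w$, then
\[
x_s-(Ab(w))_s=[a_w\omega,\alpha_s]=-v^2\ip{a_{(sw)\inv}\alpha_s}{x}\le0.\qedhere
\]
\end{proof}

\begin{definition}
Let $D'$ be the diagram of a Coxeter system $(W',S')$. A \emph{contraction} $D'\to D$ is a surjection $\pi:S'\to S$ such that each fibre spans a tree with simple edges, and the remaining edges of $D'$ map bijectively onto the edges of $D$, with their labels.
\end{definition}

For such a map, $\iota(\alpha_s)=\sum_{\pi(r)=s}\alpha'_r$ is a positive root of $W'$, and $\iota$ extends to a linear isometry between the usual reflection representations. Sending $s$ to the reflection in $\iota(\alpha_s)$ therefore defines a homomorphism $\iota:W\to W'$ for which the linear map is equivariant; compare \cite{li}. These maps are compatible with composition of contractions.

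\begin{lemma}\label{contraction}
The homomorphism $\iota$ is increasing. There are a building $\Delta'$ for $(W',q)$ and a map $j:\Delta\to\Delta'$ such that $\delta'(jc,jd)=\iota(\delta(c,d))$.
\end{lemma}
\begin{proof}
The Bruhat order is generated by the relations $w<ws_\gamma$, where $\gamma$ and $w\gamma$ are positive roots. Since $\iota$ takes positive roots to positive roots, it is increasing.

Define a generalized Cartan matrix $C'$ with diagram $D'$ by $C'_{rr'}=-1$ on the edges inside fibres and $C'_{rr'}=C_{\pi(r)\pi(r')}$ on the other edges. In its root system, the sums $\beta_s$ of the simple roots in the fibres are linearly independent positive real roots. They satisfy $\beta_t(\beta_s^\vee)=C_{st}$, and no difference $\beta_s-\beta_t$ is a root, since it has coefficients of both signs. Marquis \cite{mar} shows that under these hypotheses the Lie algebra map $e_{\pm\alpha_s}\mapsto e_{\pm\beta_s}$ integrates, over any field, to a homomorphism between the minimal simply connected Kac--Moody groups of $C$ and $C'$. This homomorphism takes the positive Borel subgroup $B$ into $B'$, and the standard lift of $s$ to a lift of $\iota(s)$. So it takes $BwB$ into $B'\iota(w)B'$, and we let $j$ be the induced map on cosets.
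\end{proof}

We come to the main construction. Let $E$ be a set of simple edges of $D$, and choose one endpoint of each, called its \emph{foot}. Let $D^{(N)}$ be the diagram obtained by inserting $2N+1$ new vertices in each edge of $E$, all new edges being simple, and let $W^{(N)}$ be its Coxeter group. Sending each new vertex to the foot of its edge is a contraction, which gives $\iota_N:W\to W^{(N)}$. Define an $S\times S$ matrix $A^E$ by
\[
A^E_{ss}=1-\frac{n_s}{q+1},\qquad A^E_{st}=0\ \text{ if }\{s,t\}\in E,\qquad A^E_{st}=A_{st}\ \text{ otherwise},
\]
where $n_s$ is the number of edges of $E$ at $s$. It is block diagonal, with one block for each connected component of the graph $D-E$.

\begin{proposition}\label{stretch}
Let $K$ be a component of $D-E$ with $\nu(A^E_K)=1$. Then there is an increasing function $\psi$ of negative type on $W$ such that
\begin{enumerate}
\item[(i)] if $\iota_N(W)$ is cofinal in $W^{(N)}$ for every $N$, then $\psi$ is unbounded;
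\item[(ii)] if $K$ contains no foot and $A_K$ is not positive definite, then $\psi$ is unbounded on $W_K$.
\end{enumerate}
\end{proposition}
\begin{proof}
By the Perron--Frobenius theorem, the least eigenvalue $\mu\le0$ of $A^E_K$ has a unit eigenvector $x$ with strictly positive entries. Fix $\kappa>-\mu$. Extend $x$ by zero to $D^{(N)}$, and let $A^{(N)}$ and $b^{(N)}$ be the cosine matrix and the function $b$ of that diagram. For $w\in W$ put $b_N(w)=b^{(N)}(\iota_Nw)$.

At $v=1$ the linear map $\iota_N$, extended by $\omega\mapsto\omega$, is isometric and equivariant. So for $t\in S$ the value of $b_N(w)_t$ at $v=1$ is $b^1(w)_t$, which does not depend on $N$. The vertices of $S\setminus K$ are at distance at least $2N+2$ from $K$ in $D^{(N)}$. By Lemma~\ref{monotone}(ii), $b_N(w)_t$ is therefore bounded in $N$ for $t\in K$ and tends to $0$ for $t\in S\setminus K$. Pass to a subsequence along which $b_N(w)|_S$ converges, for every $w$, to a vector $b_\infty(w)\in\mathbb R^K$. The function
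\[
F_\infty(w)=\ip{b_\infty(w)}{x}=\lim_N\ip{b_N(w)}{x}
\]
is symmetric and increasing, and it vanishes at $1$.

Next we eliminate the new vertices from the form $\ip{A^{(N)}y}{y}$. Let $y_0,\dots,y_{l+1}$ be the coordinates of $y$ along a subdivided edge, where $l=2N+1$. The terms involving its new vertices are
\[
\sum_{i=1}^ly_i^2-\frac2\tau\sum_{i=0}^ly_iy_{i+1}.
\]
Since $\tau>2$, this expression has a minimum for fixed $y_0$ and $y_{l+1}$. Writing $\{i\}=v^{-i}-v^i$, it is attained at $y_i=(\{l+1-i\}y_0+\{i\}y_{l+1})/\{l+1\}$ and equals
\[
-\frac{\{l\}(y_0^2+y_{l+1}^2)+2\{1\}y_0y_{l+1}}{\tau\{l+1\}}.
\]
As $l\to\infty$ this quadratic form tends to $-(y_0^2+y_{l+1}^2)/(q+1)$. Hence there are $S\times S$ matrices $B_N\to A^E$ such that $\ip{A^{(N)}y}{y}\ge\ip{B_Ny|_S}{y|_S}$ for all $y$.

Suppose $\sum z_c=0$. Transport $(z_c)$ and $o$ to the building for $(W^{(N)},q)$ by Lemma~\ref{contraction}, apply \eqref{basic} there, and let $N\to\infty$. With $y=\sum z_cb_\infty(\delta(o,c))\in\mathbb R^K$ we obtain
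\[
\sum_{c,d}z_cz_dF_\infty(c,d)\le-\ip{A^E_Ky}{y}\le\kappa\ip yx^2=\kappa\Big(\sum_cz_cF_\infty(o,c)\Big)^2.
\]
By Lemma~\ref{log}, the increasing function $\psi=\log(1+\kappa F_\infty)$ is of negative type.

To prove (i), let $K_n$ consist of $K$ and the new vertices within distance $n$ of $K$. This subdiagram of $D^{(N)}$ is the same for all $N\ge n$, and so is the vector $\bar b(u):=b^{(N)}(u)$ for $u$ in its Coxeter group $U_n$. The union $K_\infty$ of these diagrams is the component $K$ of $D-E$ with $n_s$ infinite rays attached at each $s\in K$. Put $U=\bigcup_nU_n$ and
\[
\sigma_r=\sup_{u\in U}\bar b(u)_r\in[0,\infty]\qquad(r\in K_\infty).
\]
The group $U$ is directed, and the elements $u$ with $ru<u$ are cofinal in it. So parts (i) and (iii) of Lemma~\ref{monotone} give
\begin{equation}\label{super}
\sigma_r\ge x_r+\sum_{r'\ne r}c_{rr'}\sigma_{r'}\qquad(r\in K_\infty),
\end{equation}
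where the cosines are those of $K_\infty$.

Given $u\in U_n$, choose $w\in W$ with $u\le\iota_n(w)$. For $N\ge n$ the contraction $D^{(N)}\to D$ factors through $D^{(n)}$, by collapsing the middle $2(N-n)+1$ vertices of each subdivided edge. The corresponding map $W^{(n)}\to W^{(N)}$ is increasing and is the identity on $U_n$. Thus $u\le\iota_N(w)$ for all $N\ge n$, and $\ip{\bar b(u)}{x}\le F_\infty(w)$.

Assume now that $F_\infty$ is bounded. Then $\sigma$ is finite on $K$, and by \eqref{super} it is finite everywhere. Let $\sigma_0=\sigma_s,\sigma_1,\sigma_2,\dots$ be its values along a ray attached at $s$, and put $d_i=\sigma_{i+1}-v\sigma_i$. For $i\ge1$, inequality \eqref{super} says that $d_i\le v\inv d_{i-1}$. If $d_0<0$, then $d_i\to-\infty$ while $\sigma_i$ decreases, which contradicts $\sigma_i\ge0$. So $\sigma_1\ge v\sigma_s$, and each ray at $s$ contributes at least $v\sigma_s/\tau=\sigma_s/(q+1)$ to \eqref{super}. Hence $A^E_K\,\sigma|_K\ge x$ coordinatewise, and
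\[
1=\ip xx\le\ip{A^E_K\,\sigma|_K}{x}=\mu\ip{\sigma|_K}{x}\le0.
\]
This contradiction proves (i).

In case (ii), each $\iota_N$ is the identity on $W_K$. If $F_\infty$ were bounded on $W_K$, then taking the suprema over $W_K$ instead of $U$ would give a finite vector $\sigma\ge0$ with $A_K\sigma\ge x$. Pairing with a positive eigenvector for the least eigenvalue of $A_K$ gives a contradiction as before.
\end{proof}

The hypothesis of (i) does not always hold. For example, subdividing a pendant edge places $W$ in a proper parabolic subgroup. The edges we can use are those on internal paths, which also appear in the theorem of Hoffman and Smith \cite{hs} on spectral radii of subdivisions. Suppose $D$ is \emph{simply laced}, that is, all its edges are simple. Call an edge $\{s,t\}$ \emph{balanced} if it lies in an induced connected affine subdiagram whose null root $\theta$ has $\theta_s=\theta_t$.

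\begin{lemma}\label{cofinal}
Let $D'$ be obtained from a simply laced diagram $D$ by inserting one vertex $y$ in a balanced edge $\{s,t\}$, and contract $y$ to $s$. Then $\iota(W)$ is cofinal in $W'$.
\end{lemma}
\begin{proof}
We claim that for all $r\in S'$ and $w\in W$ there is $w_1\ge w$ with $\iota(w_1)r<\iota(w_1)$. If $r\ne s,y$, take the larger of $w$ and $wr$. Otherwise consider, for $k\ge0$, the positive roots of $W$ given by
\[
\gamma_k=\alpha_s+k\theta\quad\text{if }r=y,\qquad\gamma_k=\alpha_s+\alpha_t+k\theta\quad\text{if }r=s.
\]
Normalize the invariant form so that roots have square length $2$. Since $\theta_s=\theta_t$, the vector $\iota\theta$ is orthogonal to $\alpha'_s$ and $\alpha'_y$, so $(\iota\gamma_k,\alpha'_r)=1$ in both cases. As $k\to\infty$ the roots $w\gamma_k$ are eventually positive, and their heights tend to infinity. For large $k$ the element $w_1=ws_{\gamma_k}$ therefore exceeds $w$, and the root
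\[
\iota(w_1)\alpha'_r=\iota(w)\alpha'_r-\iota(w\gamma_k)
\]
is negative. This proves the claim.

If $u\le\iota(w)$, then $u\le\iota(w_1)$, and the lifting property of the Bruhat order gives $ur\le\iota(w_1)$. The lemma follows by induction on length in $W'$.
\end{proof}

\begin{proposition}\label{laced}
If $D$ is simply laced and $A$ is not positive definite, then there is an unbounded function of negative type on $W$.
\end{proposition}
\begin{proof}
List first the edges of $D$ that lie on a cycle, and then the other edges that lie on a path between two vertices of degree at least $3$. Call the list $e_1,\dots,e_p$, and put $E_i=\{e_1,\dots,e_i\}$. Let $\nu_i$ be the maximum of $\nu(A^{E_i}_K)$ over the components $K$ of $D-E_i$. By hypothesis $\nu_0\ge1$.

A component $K$ of $D-E_p$ has at most one vertex whose degree in $D$ exceeds $2$. Once that vertex is deleted, $A^{E_p}_K$ becomes strictly diagonally dominant with positive diagonal, because $\tau\inv$ and $(q+1)\inv$ are both less than $1/2$. So $\nu_p\le1$.

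The only nonzero block of $A^{E_{i+1}}-A^{E_i}$ is
\[
\frac1{q+1}\begin{pmatrix}-1&\sqrt q\\ \sqrt q&-1\end{pmatrix},
\]
so this difference is negative semidefinite on a hyperplane. Thus $\nu_i\ge2$ implies $\nu_{i+1}\ge1$. It follows that $\nu_i=1$ for some $i$, and Proposition~\ref{stretch} applies with $E=E_i$.

It remains to check cofinality. Pass from $D$ to $D^{(N)}$ by inserting one vertex at a time, treating the edges in the order of the list. Since the maps $\iota$ are increasing, it suffices by Lemma~\ref{cofinal} to show that each edge is balanced at the moment it is subdivided.

If the edge lies on a cycle, then a shortest cycle through it is an induced diagram of type $\tilde A$, on which $\theta$ is constant. If not, then every edge of $D$ on a cycle has already been subdivided, so the current diagram has no triangles. Our edge is a bridge, and it lies on a path whose two ends have degree at least $3$ and whose other vertices have degree $2$. Adding two further neighbours of each end gives an induced diagram of type $\tilde D$, and $\theta$ equals $2$ along the path.
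\end{proof}

We now return to arbitrary diagrams and parameters.

\begin{theorem}\label{main}
Let $\Delta$ be a building for $(W,q)$, and suppose that $q_s$ is a prime power whenever $s$ is an endpoint of a simple edge. Then the following are equivalent:
\begin{enumerate}
\item[(i)] all $m_{st}$ are finite and the cosine matrix $A$ is positive definite;
\item[(ii)] $C^*_u(W,q)$ contains a Kazhdan projection;
\item[(iii)] every function of negative type on $W$ is bounded.
\end{enumerate}
If a unimodular locally compact group $G$ acts continuously and properly on $\Delta$, preserving $\delta$ and with finitely many orbits, then they are also equivalent to
\begin{enumerate}
\item[(iv)] $G$ has property (T).
\end{enumerate}
\end{theorem}
\begin{proof}
The new implication is (iii) $\Rightarrow$ (i). Suppose that (i) fails. By Lemma~\ref{easy}(ii) we may assume that all labels are finite. They then lie in $\{3,4,6,8\}$ by the Feit--Higman theorem \cite{feh}. Let $A^0$ be the thinning in which every entry with even label is replaced by $0$.

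If $A^0$ is positive definite, restore these entries one pair at a time, and let $A'$ be the first matrix that is not positive definite. It agrees with its predecessor on a coordinate hyperplane, so $\nu(A')=1$ and Lemma~\ref{easy}(i) applies.

Otherwise $A^0_J$ fails to be positive definite for some component $J$ of the graph of simple edges. This component has an edge, so $q_s$ is a constant prime power on it. Let $\overline W$ be the simply laced Coxeter group on $J$ defined by the simple edges. Its cosine matrix is $A^0_J$, so by Proposition~\ref{laced} it has an unbounded function $\psi$ of negative type. Commuting elements satisfy every braid relation of even length. Hence there is a $*$-homomorphism $\phi:\HH(W,q)\to\HH(\overline W,q)$ with $\phi(a_s)=a_s$ for $s\in J$ and $\phi(a_s)=1$ otherwise. It preserves $\eps$, so $w\mapsto\psi(\phi(a_w))$ is of negative type. A word that is reduced in $\overline W$ is reduced in $W$, so this function takes all the values of $\psi$. Thus (iii) fails.

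The other implications are standard. For (i) $\Rightarrow$ (ii), Lemma~\ref{gap} shows that the spectral projection $p$ of $L$ at $0$ lies in $C^*_u(W,q)$. It satisfies $f_sp=0$ and $\eps(p)=1$.

For (ii) $\Rightarrow$ (iii), let $\psi$ be of negative type. By Corollary~\ref{transfer}, Schoenberg's theorem and \eqref{product}, the formula $\varphi_t(a_w)=e^{-t\psi(w)}$ defines a state for each $t>0$. These states converge weak* to $\eps$ as $t\to0$, so $\varphi_t(p)\to1$. Since $\varphi_t(a_w)\ge\varphi_t(p)-\varphi_t(1-p)^{1/2}$ for all $w$, the function $\psi$ is bounded.

For (ii) $\Rightarrow$ (iv) we follow \cite{opp}. Given a unitary representation of $G$, consider the equivariant maps $\Phi$ from $\Delta$ to its Hilbert space, with $\|\Phi\|^2=\sum\operatorname{vol}(G_c)\inv\|\Phi(c)\|^2$, where $c$ runs over orbit representatives. Let $(a_w\Phi)(c)$ be the average of $\Phi(d)$ over $\delta(c,d)=w$. By unimodularity this is a $*$-representation of $\HH$. Averaging almost invariant vectors over the groups $G_c$ gives unit vectors $\Phi_i$ with $f_s\Phi_i\to0$ for all $s$. Hence $\ip{p\Phi_i}{\Phi_i}\to\eps(p)=1$. A nonzero map in the range of $p$ is constant on panels, hence constant, and its value is an invariant vector.

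Finally assume (iv), and let $\psi$ be of negative type. The continuous, conditionally negative function $g\mapsto\psi(o,go)$ is bounded, by Delorme's theorem \cite[Chapter 2]{bhv}. Since $\psi(c,d)^{1/2}$ is an invariant pseudometric and there are finitely many orbits, $\psi$ is bounded.
\end{proof}

The functions in Proposition~\ref{stretch} are increasing, and this allows us to make them proper whenever Theorem~\ref{main} does not forbid it.

\begin{theorem}\label{proper}
Suppose $D$ is crystallographic and all $q_s$ equal a prime power $q$. Then $W$ has a proper function of negative type if and only if every positive subset of $S$ is spherical.
\end{theorem}
\begin{proof}
If $J$ is positive, then functions of negative type are bounded on $W_J$ by Theorem~\ref{main}. This proves necessity.

Assume that all positive subsets are spherical, and let $J$ be a minimal nonspherical subset. We construct an increasing function $\psi_J$ of negative type that is unbounded on $W_J$. By Lemma~\ref{easy}(ii) we may assume that the labels of $J$ are finite. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $M_J$. Since $J$ is not positive, $\lambda_1\ge\tau>2$, so $J$ is of compact hyperbolic type.

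If $|J|=3$, then $M_J$ has trace $0$ and nonnegative determinant, so $\lambda_2\le0$. If $|J|>3$, then by the classification \cite[\S6.9]{hum} it is a cycle with labels $(3,3,3,4)$, $(3,4,3,4)$ or $(3,3,3,3,4)$. In these cases $M_J$ differs from the adjacency matrix of the cycle by a matrix of norm $\sqrt2-1$, so $\lambda_2\le2\cos(2\pi/5)+\sqrt2-1<\sqrt2$. Thus $\lambda_2<\sqrt q<\lambda_1$ in every case.

Form a diagram $\hat D$ by joining each $s\in J$ to a new vertex $\hat s$ with a simple edge, and moving to $\hat s$ all edges from $s$ to $S\setminus J$. Let $E$ consist of the edges $\{s,\hat s\}$, with feet $\hat s$. Then $J$ is a component of $\hat D-E$, and its block is $\tau\inv(\sqrt q-M_J)$, which has $\nu=1$. Proposition~\ref{stretch}(ii) gives an increasing function $\hat\psi$ of negative type for $\hat D$ that is unbounded on $W_J$.

Let $\iota$ come from the contraction $\hat s\mapsto s$. By Lemma~\ref{contraction} and Corollary~\ref{transfer}, $\psi_J=\hat\psi\circ\iota$ is increasing and of negative type. For $w\in W_J$ we have $\iota(w)=gwg\inv$, where $g$ is the product of the commuting generators $\hat s$. Restricting the pseudometric to an apartment shows that $\hat\psi^{1/2}$ is subadditive. So $\psi_J$ is unbounded on $W_J$.

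Let $\psi$ be the sum of the $\psi_J$, and suppose that some set $\{\psi\le R\}$ is infinite. Since $\psi$ is increasing, K\"onig's lemma gives an infinite reduced word whose prefixes all lie in this set. The letters that occur infinitely often form a nonspherical set $T$, and every word in $T$ is a subword of some prefix. Hence $\psi\le R$ on $W_T$. This is impossible, since $T$ contains a minimal nonspherical subset.
\end{proof}

\section{Examples}

\begin{example}\label{weyl}
Let $\Gamma$ act Weyl-transitively on a thick, locally finite building $\Delta$ of finite rank, and let $\Gamma_0$ be the stabilizer of a chamber. Then $(\Gamma,\Gamma_0)$ is a Hecke pair with $\HH(\Gamma,\Gamma_0)\cong\HH(W,q)$. The closure $G$ of the image of $\Gamma$ in $\operatorname{Aut}\Delta$ is generated by the compact stabilizers of panels, so it is unimodular. The stabilizer of a residue that is a projective plane is doubly transitive on its points. By the Ostrom--Wagner theorem \cite{ow} the plane is then Desarguesian, so its order is a prime power. Theorem~\ref{main} therefore applies with no further hypothesis.

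\begin{proposition}
The algebra $C^*_u(\Gamma,\Gamma_0)$ has a Kazhdan projection if and only if $G$ has property (T), and this happens if and only if all $m_{st}$ are finite and $A$ is positive definite.
\end{proposition}

\begin{remark}
Theorem~\ref{main} also covers uniform lattices, with no transitivity assumption. There we do need the hypothesis on the orders of the planes, because Lemma~\ref{contraction} uses a field.
\end{remark}
\end{example}

\begin{example}
Let $\Lambda$ be the minimal simply connected split Kac--Moody group over $\mathbb F_q$ with generalized Cartan matrix $C$. Let $G_\pm$ be the closures of its images in the automorphism groups of its two buildings $\Delta_\pm$. Here $m_{st}$ is finite exactly when $C_{st}C_{ts}\le3$, and then $M_{st}=\sqrt{C_{st}C_{ts}}$. So $J\subset S$ is positive exactly when
\begin{equation}\label{km}
C_{st}C_{ts}\le3\ \text{ for distinct }s,t\in J\qquad\text{and}\qquad\|M_J\|<\sqrt q+1/\sqrt q.
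\end{equation}

\begin{proposition}
Each of the groups $\Lambda$ and $G_\pm$ has property (T) if and only if $S$ satisfies \eqref{km}. Each has the Haagerup property if and only if every $J\subset S$ satisfying \eqref{km} is spherical.
\end{proposition}
\begin{proof}
For $G_\pm$ the first assertion is a case of Example~\ref{weyl}, and property (T) passes from $\Lambda$ to $G_\pm$ by density. Conversely, if $\sum_wq^{-\ell(w)}<\infty$, then $\Lambda$ modulo its finite centre is a lattice in $G_+\times G_-$ \cite{rem,cr}. So it suffices to show that this series converges when $S$ is positive.

For real $r\ge q$, consider the regular representation of $\HH(W,r)$ on $\ell^2(W)$. In it, $1-f_s$ is the projection onto the closed span of the vectors $e_w+\sqrt r\,e_{sw}$ with $sw>w$. The operator $L_r=\sum_s(1-f_s)$ is norm continuous in $r$. Since $f_s\mapsto1-f_s$ defines a $*$-automorphism of $\HH(W,r)$, Lemma~\ref{gap} gives $L_r$ a spectral gap above $0$ that is uniform for $r\ge q$. Hence the projection onto $\ker L_r$ is norm continuous too. This kernel consists of the square-summable multiples of $w\mapsto(-\sqrt r)^{-\ell(w)}$. It is nonzero for large $r$, and therefore also for $r=q$.

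Suppose every positive subset is spherical, and let $\psi$ be the function given by Theorem~\ref{proper}. It yields proper conditionally negative kernels on $\Delta_\pm$. Since $G_\pm$ acts properly on $\Delta_\pm$ and $\Lambda$ acts properly on $\Delta_+\times\Delta_-$, all three groups have the Haagerup property. If instead $J$ is positive and not spherical, then the Kac--Moody group of $C_J$ has property (T). Its image in $\Lambda$ has unbounded orbits in both buildings, so none of the three groups has the Haagerup property.
\end{proof}
\end{example}

\begin{example}
If the Dynkin diagram is a simply laced $k$-regular graph, then $\Lambda$ has property (T) exactly when $\sqrt q+1/\sqrt q>k$. For every cubic graph the condition is $q\ge7$. If the diagram is a path on $n\ge11$ vertices with all labels $6$, then $\Lambda$ has the Haagerup property for $q=2,3$, it has property (T) for $q\ge11$, and it has neither for $q=4,5,7,8,9$. Both families contain diagrams whose cosine matrices have arbitrarily many negative eigenvalues for each $q$ below the threshold.
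\end{example}

\end{document}
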